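\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Fset}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\minrank}{minrk}
\DeclareMathOperator{\Ex}{\mathbb{E}}

\begin{document}

\title{{\bf Lower Bounds on Non-linear Index Coding for Random Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An {\em index code} for a graph on $n$ vertices is a broadcast from which every vertex can recover its own message, given the messages of its neighbors. Lubetzky and Stav asked in 2007 how long such a code must be for a random graph. For scalar linear codes on $G(n,1/2)$ the answer is $\Theta(n/\log n)$. For general codes, the best lower bound has remained the independence number, which is about $2\log_2 n$.

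This paper improves that bound. With one-bit messages, every index code for a typical $G(n,1/2)$ has length at least $(\frac14-o(1))\log_2^2 n$, and a bound of order $\log^2(np)/p$ holds down to constant average degree. For sparse random graphs, including those of any constant average degree, we determine the optimal length up to an additive $o(n)$: it is attained by sending one xor for each edge of a maximum matching. Our method also gives a trade-off, valid for all directed graphs, between the length of an index code and the minrank of the complement. It implies that matching vector families in $\Z_6^k$ have size at most $2^{O(\sqrt{k\log k})}$, improving the bound $2^{O(k/\log k)}$ that follows from the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

The {\em index coding} problem of Birk and Kol~\cite{BK} involves one sender and $n$ receivers. The sender has a word $x\in\{0,1\}^n$, and the $i$th receiver wants the bit $x_i$. A side information graph $G$ on the vertex set $[n]=\{1,\ldots,n\}$ specifies what the receivers already know: the $i$th receiver has $x_j$ for every neighbor $j$ of $i$. The sender must satisfy all of them with a single broadcast, and we write $\beta_1(G)$ for the smallest number of bits that suffices. The receivers of an independent set know nothing about each other's bits, whereas those of a clique can be served by a single xor. Hence $\beta_1(G)$ lies between the independence number $\alpha(G)$ and the clique cover number of $G$.

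Linear solutions have a well-developed theory. Their optimal length is the minrank of $G$~\cite{BBJK}, and the same parameter governs the {\em embedded} and {\em task-based} variants of Porter and Wootters~\cite{PW}, in which the receivers do the broadcasting themselves. Lower bounds on minrank do not extend to general codes, since Lubetzky and Stav~\cite{LS} constructed graphs with $\beta_1(G)\le n^{\eps}$ whose minrank over $\Fset_2$ is at least $n^{1-\eps}$. Results for general codes therefore often rest on independent sets. For example, Haviv~\cite{Haviv} showed that the task-based restriction can increase the length quadratically, and his result covers non-linear codes because its lower bound is witnessed by independent sets.

The difference between the two settings is especially large for random graphs. Lubetzky and Stav~\cite{LS} asked for the typical value of $\beta_1(G)$ when $G$ is drawn from the distribution $G(n,p)$. For $p=1/2$ the elementary bounds above give
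\[ (2-o(1))\cdot\log_2 n \le \beta_1(G) \le O(n/\log n).\]
Golovnev, Regev, and Weinstein~\cite{GRW} proved that the upper bound is tight for linear codes. Their proof is a union bound over low-rank matrices. A non-linear code may take exponentially many bits to describe, while the graph supplies only $\binom n2$ random bits, so this approach does not apply to it. To our knowledge, no lower bound of larger order than $\alpha(G)$ has been proved for general codes.

\subsection{Our Contribution}

We prove such lower bounds for both dense and sparse random graphs. Throughout, $\log$ denotes the base $2$ logarithm, and `with high probability' means with probability tending to $1$ as $n$ grows.

\begin{theorem}\label{thm:main}
Let $G\sim G(n,p)$.
\begin{enumerate}
\item\label{itm:dense} If $p\in(0,1)$ is fixed, then with high probability
\[\beta_1(G)\ge\Big(\frac14-o(1)\Big)\cdot\frac{\log^2 n}{\log(1/(1-p))}.\]
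\item\label{itm:all} There are absolute constants $c,d_0>0$ such that if $d_0/n\le p\le 1/2$, then with high probability
\[\beta_1(G)\ge c\cdot\frac{\log^2(np)}{p}.\]
\end{enumerate}
\end{theorem}

In the range of the second item the independence number is $\Theta(\log(np)/p)$~\cite{Frieze}. The theorem thus gains a factor of order $\log(np)$, which for fixed $p$ is a quadratic improvement. It does not determine $\beta_1(G)$ for dense graphs, where a large gap to the upper bound remains.

For sufficiently sparse graphs we answer the question of Lubetzky and Stav asymptotically, for messages of any fixed length. Let $\beta_\ell(G)$ be the optimal broadcast length when every message has $\ell$ bits, and let $\nu(G)$ be the size of a maximum matching. Sending the xor of every matched pair, and the other messages uncoded, gives $\beta_\ell(G)\le\ell\cdot(n-\nu(G))$.

\begin{theorem}\label{thm:sparse}
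Fix an integer $\ell\ge1$ and $\eps\in(0,1)$, and suppose that $(2^\ell-1)\cdot np\le(1-\eps)\cdot\ln\ln n$. Then with high probability $G\sim G(n,p)$ satisfies
\[\beta_\ell(G)=\ell\cdot(n-\nu(G))-o(n).\]
\end{theorem}

For a large constant average degree $d$, this shows that $\beta_1(G)$ is close to $n/2$, whereas the independence number is only about $2n\ln d/d$.

The method behind Theorem~\ref{thm:main} is not limited to random graphs. The role of randomness can be played by a low-rank matrix for the complement $\overline G$.

\begin{theorem}\label{thm:tradeoff}
Let $G$ be a directed graph on $n$ vertices, let $\Fset$ be a field, and put $r=\minrank_\Fset(\overline G)$. Then $\beta_1(G)\ge t\log n-t^2\log(4r)$ for every integer $t\ge1$. Consequently,
\[\log n\le 2\sqrt{\beta_1(G)\cdot\log(4r)}+\log(4r).\]
\end{theorem}

A {\em matching vector family} of size $n$ in $\Z_m^k$ consists of vectors $u_1,\ldots,u_n,v_1,\ldots,v_n\in\Z_m^k$ such that $\langle u_i,v_j\rangle=0$ if and only if $i=j$. Such families underlie constructions of locally decodable codes~\cite{Efremenko,DGY}, and the case $m=6$ underlies the two-server private information retrieval scheme of~\cite{DG}.

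\begin{corollary}\label{cor:MV}
For every fixed odd prime $q$, every matching vector family in $\Z_{2q}^k$ has size at most $2^{O(\sqrt{k\log k})}$.
\end{corollary}

We also show that every task-based embedded index code for a typical $G(n,1/2)$, linear or not, has length $\Omega(\log^3 n)$. Finally, we show that the standard linear program based on Shannon's entropy inequalities has value only $O(\log n)$ on this graph, so it cannot yield Theorem~\ref{thm:main}.

The proofs of Theorems~\ref{thm:main} and~\ref{thm:tradeoff} consider only inputs that differ from a fixed word on a small acyclic set. If too many of these inputs are encoded alike, then the graph contains a small configuration whose definition does not mention the code. We exclude this configuration by a union bound in the first case and by a rank argument in the second. Theorem~\ref{thm:sparse} follows from an estimate on a high moment of the number of inputs that are encoded alike.

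\subsection{Related Work}

A lower bound of order $\sqrt n$ on linear index coding for dense random graphs appears in~\cite{LS,HL}. The tight bound of~\cite{GRW} was extended to all fields in~\cite{ABGMM}. For general codes, the main tools have been acyclic induced subgraphs and the confusion graph~\cite{BBJK,AHLSW}, and the entropy linear program of Blasiak, Kleinberg, and Lubetzky~\cite{BKL}. We work with the independent sets of the confusion graph, also known as storage codes~\cite{Mazumdar}. There are triangle-free graphs with index codes of length $o(n)$~\cite{BSY,HX}, so Theorem~\ref{thm:sparse} is not explained by the scarcity of triangles.

Matching vector families of superpolynomial size modulo $6$ were constructed by Grolmusz~\cite{Grolmusz}. Bhowmick, Dvir, and Lovett~\cite{BDL} derived the upper bound $2^{O(k/\log k)}$, for every fixed modulus, from the polynomial Freiman--Ruzsa conjecture, which has since been proved for bounded torsion~\cite{GGMT}. We recall that bounds of roughly the form in Corollary~\ref{cor:MV} were recently announced by Aggarwal and Obremski and by Saraogi for {\em $3$-restricted} families, whose inner products take only three values. We have not been able to consult these manuscripts. As we recall it, the latter applies the polynomial method to collisions among sums of the vectors, and that idea, which we use in Theorem~\ref{thm:tradeoff}, should be credited to it. Theorem~\ref{thm:tradeoff} applies to non-linear codes, and Corollary~\ref{cor:MV} places no restriction on the nonzero inner products.

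Several other ingredients of our proofs are known. We use the induction from the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}, the passage to a spread link as in~\cite{ALWZ}, and a variant of the relation between rank and sparsity from~\cite{GRW}. The moment computation for Theorem~\ref{thm:sparse} is of the kind used for Bowen's $f$-invariant~\cite{Bowen} and for the entropy inequalities of Backhausz and Szegedy~\cite{BS}.

\subsection{Outline}

Section~\ref{sec:prelim} contains the definitions and the known results that we use. Section~\ref{sec:proofs} proves the three theorems and the corollary, and then treats task-based codes and the entropy linear program. Section~\ref{sec:remarks} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

Side information graphs have no loops, and an undirected edge is viewed as two opposite directed edges. The random graph $G(n,p)$ is undirected. We write $N(v)$ for the set of out-neighbors of $v$, $G[U]$ for the subgraph induced by $U$, $x|_U$ for the restriction of a word $x$ to $U$, and $1_U$ for the characteristic vector of $U$. A set of vertices is {\em acyclic} if it induces no directed cycle. In an undirected graph, the acyclic sets are thus exactly the independent sets. Let $a_t(G)$ denote the number of acyclic sets of size $t$ in $G$.

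\paragraph{Index coding.}
No restriction is placed on the encoding and decoding functions in the following definition.

\begin{definition}
Let $G$ be a directed graph on $[n]$, and let $\Sigma=\{0,1\}^\ell$.
\begin{enumerate}
\item An {\em index code} of length $k$ for $G$ over $\Sigma$ is a function $E:\Sigma^n\to\{0,1\}^k$ such that for every $v\in[n]$, the pair $(E(x),x|_{N(v)})$ determines $x_v$. The smallest such $k$ is denoted by $\beta_\ell(G)$.
\item A {\em storage code} for $G$ over $\Sigma$ is a set $C\subseteq\Sigma^n$ such that for every $v\in[n]$, any two words of $C$ that agree on $N(v)$ also agree on $v$.
\end{enumerate}
\end{definition}

Every preimage $E^{-1}(w)$ of an index code is a storage code. Taking the largest one gives the following.

\begin{claim}\label{claim:storage}
Every directed graph $G$ on $n$ vertices has a storage code over $\{0,1\}^\ell$ of size at least $2^{\ell n-\beta_\ell(G)}$.
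\end{claim}

\begin{definition}
A matrix $B\in\Fset^{n\times n}$ {\em represents} a directed graph $G$ on $[n]$ if its diagonal entries are nonzero and $B_{i,j}=0$ whenever $j\notin N(i)\cup\{i\}$. The {\em minrank} $\minrank_\Fset(G)$ is the smallest rank of such a matrix.
\end{definition}

\begin{theorem}[\cite{BBJK}]\label{thm:BBJK}
Every directed graph $G$ satisfies $\beta_1(G)\le\minrank_{\Fset_2}(G)$.
\end{theorem}

\paragraph{Task-based codes.}
In an {\em embedded} index code for an undirected graph, each vertex $s$ may broadcast a function of $x|_{N(s)}$. The code is {\em task-based} if every receiver decodes from its side information and the broadcast of one fixed vertex. A {\em neighborhood partition} is a partition $(N_s)_{s\in S}$ of the vertex set into nonempty parts, indexed by a set $S$ of vertices, with $N_s\subseteq N(s)$ for all $s\in S$.

\begin{lemma}[\cite{Haviv}, following~\cite{PW}]\label{lemma:tb}
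For a graph $G$ without isolated vertices and one-bit messages, the smallest total length of a task-based embedded index code is the minimum of $\sum_{s\in S}\beta_1(G[N_s])$ over the neighborhood partitions of $G$.
\end{lemma}

\paragraph{Fractional matchings.}
We use three classical facts about undirected graphs (see, e.g.,~\cite{Schrijver}). The minimum weight of a fractional vertex cover equals the maximum weight $\nu^*(G)$ of a fractional matching. Some optimal fractional vertex cover takes values in $\{0,\frac12,1\}$. Some optimal fractional matching consists of vertex-disjoint edges of weight $1$ and odd cycles whose edges have weight $\frac12$.

\section{Proofs}\label{sec:proofs}

\subsection{Compatible Families}

Call a family $\calF$ of vertex sets {\em compatible} if for all $T,T'\in\calF$, every vertex of the symmetric difference $T\triangle T'$ has an out-neighbor in $T\triangle T'$. For a set $Y$, the {\em link} of $\calF$ at $Y$ is the family
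\[\calF_Y=\{T\setminus Y\mid Y\subseteq T\in\calF\}.\]
Passing to a link preserves symmetric differences. Hence a link of a compatible family of acyclic sets is again a compatible family of acyclic sets.

\begin{lemma}\label{lemma:packing}
If every compatible family of acyclic $t$-sets in $G$ has size at most $K$, then $2^{\beta_1(G)}\cdot K\ge a_t(G)$.
\end{lemma}

\begin{proof}
Let $C\subseteq\Fset_2^n$ be the storage code given by Claim~\ref{claim:storage}. For $z\in\Fset_2^n$, consider the family of all acyclic $t$-sets $T$ with $z+1_T\in C$. The words $z+1_T$ and $z+1_{T'}$ differ exactly on $T\triangle T'$, so the definition of a storage code implies that this family is compatible. For a uniformly chosen $z$, its expected size is $a_t(G)\cdot|C|/2^n\ge a_t(G)\cdot2^{-\beta_1(G)}$.
\end{proof}

We bound the size of compatible families through the following configuration.

\begin{definition}
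An {\em $s$-fan} of size $M$ in $G$ consists of pairwise disjoint $s$-sets $P_1,\ldots,P_M$ and vertices $v_i\in P_i$, such that $N(v_i)\cap P_j=\emptyset$ if and only if $i=j$. Let $\phi_s(G)$ denote the largest size of an $s$-fan in $G$.
\end{definition}

\begin{lemma}\label{lemma:fans}
For every directed graph $G$ and every $t\ge1$,
\[2^{\beta_1(G)}\cdot\prod_{s=1}^t\big(s\cdot\phi_s(G)\big)\ge a_t(G).\]
\end{lemma}

\begin{proof}
Let $K_s$ be the largest size of a compatible family of acyclic $s$-sets, so that $K_0=1$. By Lemma~\ref{lemma:packing}, it suffices to prove that $K_s\le s\cdot\phi_s(G)\cdot K_{s-1}$ for $s\ge1$.

Let $\calF$ be such a family, and let $P_1,\ldots,P_M$ be a maximal collection of pairwise disjoint members of $\calF$. Since $P_i$ is acyclic, it contains a vertex $v_i$ with no out-neighbor in $P_i$. For $j\ne i$, compatibility gives $v_i$ an out-neighbor in $P_i\cup P_j$, and this out-neighbor must lie in $P_j$. We have thus found an $s$-fan, so $M\le\phi_s(G)$. By maximality, every member of $\calF$ contains one of the $sM$ vertices of $P_1\cup\cdots\cup P_M$. The link of $\calF$ at each of these vertices has at most $K_{s-1}$ members, and the inequality follows.
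\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Fixed edge probability.}
Item~\ref{itm:dense} is the case $U=[n]$ of the next proposition. The general case will be needed for task-based codes.

\begin{proposition}\label{prop:hereditary}
Fix $p\in(0,1)$ and put $b=1/(1-p)$. With high probability, $G\sim G(n,p)$ satisfies
\[\beta_1(G[U])\ge\Big(\frac14-o(1)\Big)\cdot\frac{\log^2|U|}{\log b}\]
simultaneously for all $U\subseteq[n]$ with $|U|\ge\sqrt n$.
\end{proposition}

\begin{proof}
We first bound the size of fans. For $s\ge1$, put $M=\lceil4sb^s\ln n\rceil+1$. There are at most $n^{sM}$ choices of disjoint $s$-sets $P_1,\ldots,P_M$ with marked vertices $v_i\in P_i$. Fix one of them. For $i<j$, the vertex $v_i$ has a neighbor in $P_j$ with probability $1-b^{-s}$. These $\binom M2$ events involve disjoint sets of vertex pairs and are therefore independent. The probability that $G$ has an $s$-fan of size $M$ is thus at most
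\[n^{sM}\cdot\exp\Big(-b^{-s}\binom M2\Big)\le n^{-sM}\le n^{-s}.\]
Summing over $s$, we get that with high probability
\begin{equation}\label{eq:fans}
\phi_s(G)\le5sb^s\ln n\qquad\mbox{for all }s\ge1.
\end{equation}
A fan in an induced subgraph is a fan in $G$, so the same bound holds for every $G[U]$.

We next count independent sets. Fix $\delta\in(0,1/4)$ and put $b'=b/(1-2\delta)$. By the Chernoff bound, a fixed set $W$ of size $w\ge n^{1/4}$ spans fewer than $(1-\delta)w^2/(2b)$ non-edges with probability $e^{-\Omega(w^2)}$. There are at most $n^w$ sets of this size, so with high probability this happens for no such $W$. By averaging, every $W$ with $|W|\ge n^{1/4}$ then contains at least $\delta|W|/b$ vertices that have at least $|W|/b'$ non-neighbors among the other vertices of $W$.

Let $|U|\ge\sqrt n$ and $t=\lfloor\log|U|/(2\log b')\rfloor$. Starting from $W=U$, repeatedly choose a vertex as above and replace $W$ by the set of its non-neighbors in $W$. During the first $t$ steps we have $|W|\ge|U|^{1/2}\ge n^{1/4}$, so the process does not get stuck. The chosen vertices form an independent set, and each such set arises in at most $t!$ orders. Therefore
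\[a_t(G[U])\ge\prod_{s=1}^t\frac{\delta\,|U|}{s\,b\,(b')^{s-1}}.\]
Combining this with~\eqref{eq:fans} and Lemma~\ref{lemma:fans}, and using $b\le b'$, we obtain
\[\beta_1(G[U])\ge t\log|U|-t^2\log b'-O(t\log\log n)=\frac{\log^2|U|}{4\log b'}-O(\log n\cdot\log\log n).\]
Since $\delta$ can be arbitrarily small, the proposition follows.
\end{proof}

\paragraph{General edge probability.}
For small $p$ the relevant value of $t$ is large, and the factors $s$ in Lemma~\ref{lemma:fans} become too costly. We therefore replace the disjoint sets of a fan by random members of a suitable link.

Put $d=np$, and assume that $p\le1/2$ and that $d\ge d_0$ for a sufficiently large constant $d_0$. Define
\[t=\Big\lfloor\frac{\ln d}{40p}\Big\rfloor,\qquad M=\lceil d^{0.1}\rceil,\qquad\kappa=d^{0.7}.\]
Then $n/d\le t\le n\ln d/(40d)$ and $(1-p)^t\ge e^{-2pt}\ge d^{-0.05}$. The number of subsets of $[n]$ of size at most $t$ is at most
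\begin{equation}\label{eq:sets}
(en/t)^t\le(ed)^t\le\exp(nd^{-0.9}).
\end{equation}
Let $R$ be a random subset of $[n]$ that contains each element independently with probability $p$. Call a tuple $(P_1,\ldots,P_M)$ of sets of size at most $t$ {\em thin} if the probability that $R$ intersects all of them is at most $d^{-0.5}$. Note that this notion does not depend on the graph.

\begin{lemma}\label{lemma:typical}
With high probability, $G\sim G(n,p)$ has the following properties.
\begin{enumerate}
\item\label{itm:count} $a_t(G)\ge d^{0.9t}$.
\item\label{itm:thin} For every thin tuple $(P_1,\ldots,P_M)$, fewer than $nd^{-0.4}$ vertices outside $P_1\cup\cdots\cup P_M$ have a neighbor in every $P_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed set $S$ of size at most $t$, the number of vertices outside $S$ with no neighbor in $S$ is binomial with mean at least $nd^{-0.05}/2$. It is smaller than $nd^{-0.05}/4$ with probability at most $\exp(-nd^{-0.05}/16)$. By~\eqref{eq:sets}, with high probability this occurs for no $S$. Choosing the vertices of an independent set one at a time, we then get $a_t(G)\ge(nd^{-0.05}/(4t))^t\ge d^{0.9t}$.

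Now fix a thin tuple. The vertices outside its union have a neighbor in every $P_j$ independently, each with probability at most $d^{-0.5}$. The probability that at least $nd^{-0.4}$ of them do so is at most $(ed^{-0.1})^{nd^{-0.4}}\le\exp(-nd^{-0.4})$. By~\eqref{eq:sets} there are at most $\exp(2nd^{-0.8})$ tuples, and a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item~\ref{itm:all}]
Let $G$ satisfy Lemma~\ref{lemma:typical}. We show that every compatible family of independent $t$-sets has fewer than $d^{0.8t}$ members. Lemma~\ref{lemma:packing} then gives $\beta_1(G)\ge0.1\cdot t\log d=\Omega(\log^2(np)/p)$.

Suppose that $\calF$ is such a family with $|\calF|\ge d^{0.8t}$. Let $Y$ be maximal under inclusion subject to $|\calF_Y|\ge\kappa^{-|Y|}|\calF|$, a condition that the empty set satisfies. Put $\calL=\calF_Y$ and $s=t-|Y|$, and let $P$ be a uniformly random member of $\calL$. The maximality of $Y$ gives
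\begin{equation}\label{eq:spread}
\Pr[Z\subseteq P]\le\kappa^{-|Z|}\qquad\mbox{for every }Z\subseteq[n].
\end{equation}
We have $|\calL|\ge\kappa^{-t}|\calF|\ge d^{0.1t}$. This forces $s>t/20$, since otherwise $|\calL|\le\binom ns\le(20ed)^{t/20}<d^{0.1t}$. Let $D$ be the union of the members of $\calL$. Summing~\eqref{eq:spread} over the singletons of $D$ yields $s\le|D|/\kappa$, hence
\begin{equation}\label{eq:large}
|D|\ge\kappa t/20\ge nd^{-0.3}/20.
\end{equation}

We claim that some $M$ members of $\calL$ form a thin tuple. Define $\xi(R)=\Pr_P[P\cap R=\emptyset]$, so that $\Ex\xi=(1-p)^s\ge d^{-0.05}$. Let $P'$ be an independent copy of $P$. Using $(1-p)^{-1}\le1+2p$ and~\eqref{eq:spread}, we get
\[\frac{\Ex[\xi^2]}{(\Ex\xi)^2}=\Ex\big[(1-p)^{-|P\cap P'|}\big]\le\Ex_{P'}\sum_{Z\subseteq P'}(2p)^{|Z|}\Pr_P[Z\subseteq P]\le\Big(1+\frac{2p}{\kappa}\Big)^s\le1+d^{-0.6}.\]
By Chebyshev's inequality, $\xi<d^{-0.05}/2$ with probability at most $4d^{-0.6}$. If $P_1,\ldots,P_M$ are independent copies of $P$, then $R$ intersects all of them with probability
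\[\Ex\big[(1-\xi)^M\big]\le4d^{-0.6}+\exp(-d^{0.05}/2)\le d^{-0.5}.\]
Some outcome $(P_1,\ldots,P_M)$ is therefore thin, and we fix it.

Let $v\in D$ lie outside $P_1\cup\cdots\cup P_M$, and choose $Q\in\calL$ with $v\in Q$. Since $\calL$ is compatible, $v$ has a neighbor in $Q\triangle P_j$ for every $j$. Since $Q$ is independent, this neighbor lies in $P_j$. Item~\ref{itm:thin} of Lemma~\ref{lemma:typical} now gives $|D|\le nd^{-0.4}+Mt\le2nd^{-0.4}$, which contradicts~\eqref{eq:large}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}

Put $\Sigma=\{0,1\}^\ell$ and $q=2^\ell$. We work in the configuration model. Given a degree sequence $(d_v)_{v\in[n]}$ with sum $2m$, every vertex $v$ owns $d_v$ ordered half-edges, and a {\em pairing} is one of the $(2m-1)!!$ perfect matchings on the half-edges. Every pairing defines a multigraph on $[n]$.

A {\em decoding system} supported on $U\subseteq[n]$ is a sequence $f$ of functions $f_v:\Sigma^{d_v}\to\Sigma$, where $f_v$ is identically zero for $v\notin U$. For a pairing $\pi$, let $C(\pi,f)$ be the set of all $x\in\Sigma^n$ such that
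\[x_v=f_v(x_{w_1},\ldots,x_{w_{d_v}})\qquad\mbox{for every }v,\]
where $w_j$ is the owner of the half-edge paired with the $j$th half-edge of $v$. The advantage of this setting is that $f$ can be fixed before the edges are drawn.

\begin{lemma}\label{lemma:moment}
Let $f$ be a decoding system supported on $U$, let $M\ge1$ be an integer, and put $L=q^M$. A uniformly random pairing $\pi$ satisfies
\[\Ex\big[|C(\pi,f)|^M\big]\le(2m+1)^{L^2+1}\cdot L^{|U|/2}.\]
\end{lemma}

\begin{proof}
We count the choices of a pairing $\pi$ together with $M$ words of $C(\pi,f)$. The words assign to each vertex $v$ a label $y_v\in\Sigma^M$, which is zero outside $U$. The {\em near label} of a half-edge $h$ is the label of its owner, and its {\em far label} $z_h$ is the near label of its partner. For $a,b\in\Sigma^M$, let $m_{ab}$ be the number of half-edges with near label $a$ and far label $b$. Then $m_{ab}=m_{ba}$, and we put $m_a=\sum_bm_{ab}$. There are at most $(2m+1)^{L^2}$ possible arrays $(m_{ab})$. Fix one of them.

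We bound the number of possible pairs $(y,z)$ in two ways. Choosing first $y$ and then the far labels, we see that it is at most
\[A_1=L^{|U|}\cdot\prod_a\frac{m_a!}{\prod_bm_{ab}!}.\]
On the other hand, $z$ determines $y$ through the functions $f_v$, and every label $a$ occurs exactly $m_a$ times in $z$. Hence the number is also at most
\[A_2=\frac{(2m)!}{\prod_am_a!}.\]
It is therefore at most
\[\sqrt{A_1A_2}=L^{|U|/2}\cdot\Big(\frac{(2m)!}{\prod_{a,b}m_{ab}!}\Big)^{1/2},\]
where the product ranges over ordered pairs of labels.

Given $(y,z)$, the pairing must match the half-edges labeled $(a,b)$ with those labeled $(b,a)$. Order the labels arbitrarily, and set $(-1)!!=1$. Since $(j-1)!!\le\sqrt{j!}$, the number of such pairings is at most
\[\prod_{a<b}m_{ab}!\cdot\prod_a(m_{aa}-1)!!\le\Big(\prod_{a,b}m_{ab}!\Big)^{1/2}.\]
Each array thus contributes at most $L^{|U|/2}\sqrt{(2m)!}$ to the count. Finally, $(2m)!!\le(2m+1)!!$ implies that $\sqrt{(2m)!}\le(2m+1)\cdot(2m-1)!!$. Summing over the arrays and dividing by the number of pairings proves the lemma.
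\end{proof}

With $M$ of order $\log n$, this estimate is strong enough for a union bound over all decoding systems.

\begin{lemma}\label{lemma:half}
Under the assumptions of Theorem~\ref{thm:sparse}, put $\eta=(\ln n)^{-\eps/4}$. With high probability, for every $U\subseteq[n]$, every storage code for $G[U]$ over $\Sigma$ has size at most $q^{|U|/2+\eta n}$.
\end{lemma}

\begin{proof}
Call a simple graph {\em bad} if it violates the conclusion, and call a degree sequence {\em light} if $\sum_vq^{d_v}\le n(\ln n)^{1-\eps/2}$. In $G(n,p)$,
\[\Ex[q^{d_v}]=(1+(q-1)p)^{n-1}\le e^{(q-1)np}\le(\ln n)^{1-\eps}.\]
By Markov's inequality, the degree sequence is light with high probability.

Fix a light degree sequence, and note that $2m\le n\ln n$. Take $M=\lfloor\frac14\log_qn\rfloor$. Then $L\le n^{1/4}$, so $(2m+1)^{L^2+1}\le2^n$ for large $n$. For fixed $U$ and $f$, Lemma~\ref{lemma:moment} and Markov's inequality give
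\[\Pr_\pi\big[|C(\pi,f)|>q^{|U|/2+\eta n}\big]\le2^n\cdot q^{-M\eta n}=\exp\big(-\Omega(n(\ln n)^{1-\eps/4})\big).\]
The number of pairs $(U,f)$ is at most $2^n\cdot q^{\sum_vq^{d_v}}=\exp(O(n(\ln n)^{1-\eps/2}))$. If $\pi$ defines a simple graph $G$, then every storage code for $G[U]$, extended by zeros outside $U$, is contained in $C(\pi,f)$ for some $f$ supported on $U$. It follows that for large $n$, a random pairing defines a bad simple graph with probability at most $e^{-n}$.

To pass to $G(n,p)$, put $\lambda=p/(1-p)$. Consider the random multigraph that has, independently, a Poisson$(\lambda)$ number of edges between every two vertices and a Poisson$(\lambda/2)$ number of loops at every vertex. The probability of a multigraph with $m$ edges and multiplicities $k_{uv}$ is proportional to
\[\frac{\lambda^m}{\prod_{u<v}k_{uv}!\cdot\prod_v2^{k_{vv}}k_{vv}!}.\]
For a fixed degree sequence, this is proportional to the number of pairings that define the multigraph. Conditioned on its degrees, the multigraph therefore follows the configuration model. Conditioned on being simple, it follows $G(n,p)$. It is simple with probability
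\[\big((1+\lambda)e^{-\lambda}\big)^{\binom n2}\cdot e^{-\lambda n/2}\ge\exp(-\lambda^2n^2/4-\lambda n/2)=e^{-o(n)}.\]
Hence $G(n,p)$ is bad and has a light degree sequence with probability at most $e^{-n+o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
The upper bound was explained in the introduction. For the lower bound, let $G$ satisfy Lemma~\ref{lemma:half}, and let $C$ be a storage code for $G$ over $\Sigma$. Take an optimal fractional vertex cover with values $0$, $\frac12$, and $1$ on the sets $V_0$, $U$, and $V_1$, respectively. All neighbors of a vertex of $V_0$ lie in $V_1$. Hence the words of $C$ with a given restriction to $V_1$ also agree on $V_0$, and their restrictions to $U$ are distinct and form a storage code for $G[U]$. Therefore
\[|C|\le q^{|V_1|+|U|/2+\eta n}=q^{\nu^*(G)+o(n)}.\]
Claim~\ref{claim:storage} gives $\beta_\ell(G)\ge\ell\cdot(n-\nu^*(G))-o(n)$.

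It remains to compare $\nu^*(G)$ with $\nu(G)$. Rounding an optimal fractional matching loses $\frac12$ for each of its vertex-disjoint odd cycles. Put $g=\lceil\sqrt{\ln n}\,\rceil$. At most $n/g$ of these cycles are longer than $g$, and the expected number of cycles of length at most $g$ in $G$ is at most $\sum_{j=3}^g(np)^j\le n^{o(1)}$. Thus $\nu^*(G)\le\nu(G)+o(n)$ with high probability.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tradeoff}}

We need the following variant of a lemma from~\cite{GRW}.

\begin{lemma}\label{lemma:rows}
Let $B$ be a $w\times w$ matrix of rank at most $r$ whose diagonal entries are nonzero. Then at least $w/2$ rows of $B$ have at least $w/(2r)$ nonzero entries.
\end{lemma}

\begin{proof}
Let $S$ index the rows with fewer than $w/(2r)$ nonzero entries. Some set of at most $r$ of these rows spans all of them, so the union of their supports has size at most $w/2$. This union contains $S$, because the diagonal entries are nonzero.
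\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $B$ be a matrix of rank $r$ that represents $\overline G$. Let $H$ be the directed graph whose edges are the pairs $(i,j)$ with $B_{i,j}=0$. Every edge of $G$ is an edge of $H$, so $\beta_1(G)\ge\beta_1(H)$. We apply Lemma~\ref{lemma:fans} to $H$. We may assume that $n\ge(4r)^t$, since otherwise the claimed lower bound is negative.

Consider an $s$-fan $(P_i,v_i)_{i\in[M]}$ in $H$, and define an $M\times M$ matrix $A$ by
\[A_{i,j}=\prod_{w\in P_j}B_{v_i,w}.\]
The entry $A_{i,j}$ is nonzero exactly when $v_i$ has no out-neighbor in $P_j$, that is, when $i=j$. Hence $A$ has rank $M$. On the other hand, $A$ is the entrywise product of $s$ matrices of rank at most $r$, so its rank is at most $r^s$. This shows that $\phi_s(H)\le r^s$.

To count acyclic sets, start with $W_1=[n]$. At step $s\in[t]$, choose $w_s\in W_s$ whose row in $B$ has at least $|W_s|/(2r)$ nonzero entries in the columns of $W_s$. By Lemma~\ref{lemma:rows} there are at least $|W_s|/2$ choices. Then put
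\[W_{s+1}=\{w\in W_s\setminus\{w_s\}\mid B_{w_s,w}\ne0\}.\]
If $|W_s|\ge4r$, then $|W_{s+1}|\ge|W_s|/(2r)-1\ge|W_s|/(4r)$. By induction, $|W_s|\ge n/(4r)^{s-1}\ge4r$ for all $s\in[t]$. The graph $H$ has no edge from a chosen vertex to one chosen later, so $\{w_1,\ldots,w_t\}$ is acyclic. Each set arises in at most $t!$ orders, hence
\[a_t(H)\ge\prod_{s=1}^t\frac{n}{2s\,(4r)^{s-1}}.\]
Lemma~\ref{lemma:fans} and the inequality $2s^2\le4^s$ now give
\[2^{\beta_1(H)}\ge\prod_{s=1}^t\frac{n}{2s^2\,r^s\,(4r)^{s-1}}\ge\prod_{s=1}^t\frac{n}{(4r)^{2s-1}}=\frac{n^t}{(4r)^{t^2}}.\]
This proves the first assertion. For the second, rewrite the first as $\log n\le\beta_1(G)/t+t\log(4r)$ and take $t=\lceil\sqrt{\beta_1(G)/\log(4r)}\,\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MV}]
Given a matching vector family of size $n$ in $\Z_{2q}^k$, let $G$ have an edge $(i,j)$ whenever $i\ne j$ and $\langle u_i,v_j\rangle$ is even. The matrix with entries $1+\langle u_i,v_j\rangle$ modulo $2$ represents $G$, so $\beta_1(G)\le k+1$ by Theorem~\ref{thm:BBJK}. On every edge of $G$ the inner product is nonzero modulo $q$. Hence the matrix with entries $1-\langle u_i,v_j\rangle^{q-1}$ modulo $q$ represents $\overline G$, and its rank is at most $k^{q-1}+1$. Theorem~\ref{thm:tradeoff} gives $\log n=O(\sqrt{k\log k})$.
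\end{proof}

\subsection{Task-based Non-linear Codes for Random Graphs}

The lower bound of~\cite{Haviv} is proved by showing that every economical neighborhood partition has many large parts, each of which is expensive. Proposition~\ref{prop:hereditary} lets us follow the same plan for a random graph.

\begin{proposition}
With high probability, every task-based embedded index code for $G\sim G(n,1/2)$ with one-bit messages has total length $\Omega(\log^3n)$.
\end{proposition}

\begin{proof}
By the Chernoff bound and a union bound, with high probability every set of at most $\frac14\log n$ vertices has at least $n^{3/4}/2$ common non-neighbors. Consider a neighborhood partition $(N_s)_{s\in S}$. Each part contributes at least $1$ to the sum in Lemma~\ref{lemma:tb}, so we may assume that $|S|\le\log^3n$. The parts of size less than $\sqrt n$ then cover fewer than $n^{3/4}/2$ vertices. Every other vertex is adjacent to some $s\in S$ with $|N_s|\ge\sqrt n$, so there are more than $\frac14\log n$ such vertices $s$. By Proposition~\ref{prop:hereditary}, each of them contributes at least $(\frac1{16}-o(1))\log^2n$ to the sum.
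\end{proof}

\subsection{The Entropy Linear Program}

The lower bound $b_2(G)$ of~\cite{BKL} is the minimum of $X(\emptyset)$ over the nonnegative submodular functions $X$ on the subsets of $[n]$ that satisfy $X([n])=n$ and, for all $S$ and $v$,
\[0\le X(S\cup\{v\})-X(S)\le1,\qquad\quad X(S\cup\{v\})=X(S)\mbox{~~whenever~~}N(v)\subseteq S.\]
On a dense random graph, it exceeds the independence number by at most a constant factor.

\begin{proposition}
With high probability, $G\sim G(n,1/2)$ satisfies $b_2(G)\le3\lceil2\log n\rceil$.
\end{proposition}

\begin{proof}
Put $h=\lceil2\log n\rceil$, $F_v=[n]\setminus(N(v)\cup\{v\})$, and $F_I=\bigcap_{v\in I}F_v$, where $F_\emptyset=[n]$. The expected number of pairs of disjoint $h$-sets with no edge between them is at most $\binom nh^22^{-h^2}=o(1)$. So with high probability $|F_I|<h$ whenever $|I|\ge h$. By the Chernoff bound, we may also assume that $|F_v\setminus F_w|\ge h$ for all $v\ne w$. Define
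\[\rho(S)=\max\Big\{0,\ \max_{|I|\le h}\big(|S\cap F_I|+|I|-3h\big)\Big\},\qquad X(S)=n-\rho([n]\setminus S).\]
Then $X$ is nonnegative, $X([n])=n$, $X(\emptyset)\le3h$, and adding an element increases $X$ by $0$ or $1$.

Submodularity of $X$ amounts to $\rho(S)+\rho(S')\le\rho(S\cup S')+\rho(S\cap S')$. This is clear if $\rho(S)$ or $\rho(S')$ is zero. Otherwise, let $I$ and $I'$ attain the two maxima, and put $A=S\cap F_I$ and $A'=S'\cap F_{I'}$. Then
\[\rho(S)+\rho(S')=\big(|A\cup A'|+|I\cap I'|-3h\big)+\big(|A\cap A'|+|I\cup I'|-3h\big).\]
The first term is at most $\rho(S\cup S')$. If $|I\cup I'|\le h$, the second is at most $\rho(S\cap S')$. If not, then $|A\cap A'|<h$ and the second term is negative.

Finally, fix $v$ and a set $I$ with $|I|\le h$. We have $|(F_v\cup\{v\})\cap F_I|+|I|\le|F_v|+1$. This is immediate for $I\subseteq\{v\}$, and it follows from $|F_v\setminus F_w|\ge h$ when $I$ contains some $w\ne v$. Since $|F_v\cap F_I|+|I|=|F_v|+1$ for $I=\{v\}$, we get $\rho(F_v\cup\{v\})=\rho(F_v)$. This is the last constraint for $S=N(v)$, and submodularity and monotonicity extend it to all $S\supseteq N(v)$.
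\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

\begin{itemize}
\item The question of Lubetzky and Stav remains open for $G(n,1/2)$, with $\beta_1(G)$ now between orders $\log^2n$ and $n/\log n$. Our proof only compares inputs at Hamming distance $O(\log n)$, and a greedy coloring of the cube separates all such pairs using $O(\log^2n)$ bits. A bound of larger order must therefore use inputs that are further apart.

\item Theorem~\ref{thm:main} concerns one-bit messages, and in Theorem~\ref{thm:sparse} the message length is fixed before $n$ grows. Neither theorem bounds the broadcast rate $\inf_\ell\beta_\ell(G)/\ell$. It would be interesting to know whether a maximum matching is asymptotically optimal for sparse random graphs in that setting too.

\item The proof of Corollary~\ref{cor:MV} uses the fact that being even is expressed by a polynomial of degree one over $\Fset_2$. For the modulus $15$, the corresponding index code has length of order $k^2$, and the argument gives nothing new. We do not know whether the bound $2^{O(\sqrt{k\log k})}$ holds for every fixed modulus. Even modulo $6$, it is far from the size $\exp(\Omega(\log^2k/\log\log k))$ attained in~\cite{Grolmusz}.
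\end{itemize}

\end{document}
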